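\documentclass[leqno,a4paper]{amsart}
\usepackage{amsmath,amssymb,amsthm,hyperref}

\theoremstyle{plain}
\newtheorem{lem}{Lemma}[section]
\newtheorem{prop}[lem]{Proposition}
\newtheorem{cor}[lem]{Corollary}
\newtheorem{thm}[lem]{Theorem}
\newtheorem*{thm*}{Theorem}
\newtheorem*{prop*}{Proposition}
\theoremstyle{definition}
\newtheorem{ex}[lem]{Example}
\newtheorem{rem}[lem]{Remark}
\newtheorem{defn}[lem]{Definition}
\newtheorem*{nota}{Notation}

\DeclareMathOperator{\Br}{Br}
\DeclareMathOperator{\ind}{ind}
\DeclareMathOperator{\Ch}{Ch}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\PGL}{PGL}
\DeclareMathOperator{\Sp}{Sp}
\DeclareMathOperator{\tp}{top}
\DeclareMathOperator{\dlog}{dlog}
\newcommand{\F}{\mathbb{F}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cE}{\mathcal{E}}
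\newcommand{\cO}{\mathcal{O}}
\newcommand{\bu}{\mathbf{u}}
\newcommand{\fa}{\mathfrak{a}}

\title[The symbol length of algebras of prime exponent]{The exact symbol length at $p$ of central simple algebras of exponent $p$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\parindent 0em

\begin{abstract}
Let $p$ be a prime. We show that a central simple algebra of exponent $p$ and index $p^j$ over a field of characteristic different from $p$ becomes Brauer equivalent to a tensor product of at most $p^{j-1}$ symbol algebras after a finite extension of degree prime to $p$. This bound is attained for all $p$ and $j$. To prove it we parametrize modifications of a given product of symbols by towers of projective bundles, and estimate the ideals in a polynomial ring which are stable under the divided differences of the finite symplectic group. As an application we find the optimal dimension to which a quadratic form in $I^2$ can be reduced modulo $I^3$ over an extension of odd degree, in terms of the index of its Clifford algebra.
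\end{abstract}

\maketitle

\section{Introduction}

Let $p$ be a prime and let $F$ be a field containing a primitive $p$-th root of unity $\zeta$. For $a,b\in F^\times$, the symbol algebra $(a,b)$ is generated by two elements $x$ and $y$ with $x^p=a$, $y^p=b$ and $xy=\zeta yx$. By the theorem of Merkurjev and Suslin \cite{MS}, every class $\alpha$ of exponent $p$ in the Brauer group $\Br(F)$ is a sum of classes of symbol algebras. The least number of summands needed is the \emph{symbol length} $\ell(\alpha)$. It controls for example the number of parameters on which $\alpha$ depends, and the degree of an abelian splitting field of $\alpha$.

The \emph{symbol length problem} asks how large $\ell(\alpha)$ can be if the index of $\alpha$ is given, see \cite[Section 3]{ABGV} and \cite[Section 1]{Mat}. As with other invariants of $p$-primary classes, there is a version at $p$, in which one disregards extensions of degree prime to $p$. We write $\ell_p(\alpha)$ for the minimum of the symbol lengths of $\alpha$ over all such extensions.

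For $p=2$ the answer is known in small index. Albert showed that two symbols suffice in index $4$, see \cite{Alb}. Tignol showed that four suffice in index $8$, see \cite{Tig78}, and by \cite{ART} three do not. These proofs use that the algebras in question are crossed products of elementary abelian $2$-groups, which is not available in larger index. For a cyclic algebra of degree $p^j$ and exponent $p$, Tignol obtained the bound $p^{j-1}$ in \cite{Tig83}. For arbitrary algebras over fields containing a $C_m$ field, Matzri proved a bound which is exponential in the index, see \cite[Theorems 4.4 and 5.3]{Mat}. The bound recorded there for exponent $3$ and index $9$ over a general field is $277760$. In characteristic $p$, where Artin--Schreier symbols are used, Florence proved the bound $p^j-1$ in \cite{Flo}, by a method relying on the Frobenius map. The published lower bounds that we know come from indecomposable algebras, as in \cite{Jac}, and grow linearly in $j$.

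\medskip

We solve the problem at $p$ for algebras of exponent $p$ and arbitrary index.

\begin{thm*}[Theorem \ref{main} and Proposition \ref{sharp}]
Let $F$ be a field of characteristic different from $p$, and let $\alpha\in\Br(F)$ have exponent $p$ and index $p^j$. Then
\[
\ell_p(\alpha)\leq p^{j-1}.
\]
For every $p$ and every $j\geq 1$ there is such a class for which equality holds.
\end{thm*}

Thus the values $1$, $2$, $4$ found for exponent $2$ and index $2$, $4$, $8$ continue as $8$, $16$, and so on, once extensions of odd degree are allowed. The main assertion is the upper bound; the example showing equality is a cyclic algebra. We do not obtain a bound for $\ell(\alpha)$ over $F$ itself, see Remark \ref{limits}.

To prove the upper bound, we start with a product $A$ of $m$ symbol algebras and try to shorten it. The decomposition of $A$ is encoded in a grading by a symplectic space $V$ of dimension $2m$ over $\F_p$, an armature in the sense of Tignol \cite{Tig82}. Each nonzero $u\in V$ gives a way of modifying the armature, and sequences of modifications are parametrized by towers of projective bundles. The idea of using such towers and counting zero-cycles modulo $p$ comes from Rost's chain lemma, see \cite{Ros} and \cite{HW}.

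There is a natural map from $S=\Sym(V)$ to the Chow ring modulo $p$ of each tower. Let $J$ be the common kernel of these maps. If $A$ cannot be shortened, then $J$ contains all polynomials of degree $p^m\ind(A)$, see Lemma \ref{vanishing}. On the other hand, as for the Bott--Samelson varieties in \cite{Dem}, each step of a tower is governed by a divided difference operator $\Delta_u$, here the one attached to the transvection with root $u$. Hence $J$ is stable under all these operators, and we conclude with the following proposition.

\begin{prop*}[Proposition \ref{symplectic}]
Let $J\subsetneq S$ be a homogeneous ideal with $\Delta_u(J)\subset J$ for all nonzero $u\in V$. Then $S/J$ is nonzero in degree $(m-1)p^{m+1}$.
\end{prop*}

The largest ideal with this property is an ideal of generalized invariants in the sense of Kac and Peterson \cite{KP}. We prove the estimate by dividing out a Lagrangian subspace and extracting $p$-th roots, which reduces it to a similar statement for the general linear group.

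\medskip

As an application we consider a quadratic form in $I^2F$ whose Clifford invariant has index $r\geq 2$. Over an extension of odd degree, it is congruent modulo $I^3$ to a form of dimension at most $r+2$, and this dimension is optimal, see Corollary \ref{forms}.

\section{Preliminaries}\label{prelim}

Fix a prime $p$. The letter $F$ always denotes a field of characteristic different from $p$. We refer to \cite{GS} for central simple algebras and Milnor $K$-theory. We use the theorem of Merkurjev and Suslin \cite{MS} in the following form: if $F$ contains a primitive $p$-th root of unity $\zeta$, then
\begin{equation}\label{ms}
K_2(F)/pK_2(F)\to \Br(F)[p],\qquad \{a,b\}\mapsto (a,b),
\end{equation}
is an isomorphism.

\begin{defn}
For $\alpha\in\Br(F)[p]$ let $\ell_p(\alpha)$ be the minimum of $\ell(\alpha_{F'})$, where $F'$ runs through the finite extensions of $F$ of degree prime to $p$ which contain a primitive $p$-th root of unity.
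\end{defn}

Such extensions exist, because $[F(\zeta):F]$ divides $p-1$. A field is called \emph{$p$-special} if the degree of each of its finite extensions is a power of $p$. In particular it contains $\zeta$. Every field $F$ has a $p$-special algebraic extension $F^{(p)}$ all of whose finite subextensions have degree prime to $p$, see \cite[Proposition 101.16]{EKM}.

For a smooth $F$-variety $Z$ we write $\Ch(Z)$ for its Chow ring modulo $p$, graded by codimension. Let $\cE=\cL_1\oplus\dots\oplus\cL_n$ be a sum of line bundles on $Z$, let $\pi:\PP(\cE)\to Z$ be the bundle of lines in $\cE$, and set $\xi=c_1(\cO(-1))$. Then $\Ch(\PP(\cE))$ is a free $\Ch(Z)$-module with basis $1,\xi,\dots,\xi^{n-1}$, and
\begin{equation}\label{pb}
\prod_{i=1}^n\bigl(\xi-\pi^*c_1(\cL_i)\bigr)=0 .
\end{equation}
Moreover $\pi_*\xi^i=0$ for $i<n-1$, and $\pi_*\xi^{n-1}=\pm1$, see \cite[Chapter 3]{Ful}. A \emph{tower} is a variety obtained from $\Spec(F)$ by repeating this construction finitely often.

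\begin{lem}\label{injective}
Let $F$ be $p$-special, let $Z$ be a tower, and let $T\subset Z$ be an open subscheme containing $Z(F)$. Then the restriction $\Ch(Z)\to\Ch(T)$ is injective.
\end{lem}

\begin{proof}
We first show by induction that the pairing $(\gamma,\delta)\mapsto\deg(\gamma\delta)\in\F_p$ on the Chow ring of a tower is non-degenerate. With the notation above, take $\gamma=\sum_{i\leq k}\pi^*(\gamma_i)\xi^i$ with $k<n$ and $\gamma_k\neq0$. Choose $\delta$ with $\deg(\gamma_k\delta)\neq0$. Then
\[
\deg\bigl(\gamma\,\pi^*(\delta)\,\xi^{n-1-k}\bigr)=\pm\deg(\gamma_k\delta)\neq0 .
\]
Now assume that $\gamma\in\Ch(Z)$ vanishes on $T$. By the localization sequence, $\gamma$ is the class of a cycle on $Z\setminus T$. As $\Ch(Z)$ is generated by first Chern classes, the same holds for $\gamma\delta$ for every $\delta\in\Ch(Z)$. The scheme $Z\setminus T$ has no rational point and $F$ is $p$-special, so all its closed points have degree divisible by $p$. Hence $\deg(\gamma\delta)=0$ for all $\delta$, and $\gamma=0$.
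\end{proof}

\section{Armatures}\label{armatures}

In this section we assume that $\zeta\in F$. Let $m\geq1$, let $V$ be an $\F_p$-vector space of dimension $2m$ with a non-degenerate alternating form $\langle\ ,\ \rangle$, and let $A$ be a central simple $F$-algebra of degree $p^m$. We need the notion from \cite{Tig82} in families.

\begin{defn}
An \emph{armature} of $A$ over an $F$-scheme $T$ is a decomposition
\[
A\otimes_F\cO_T=\bigoplus_{v\in V}\cL_v
\]
into line bundles such that $\cL_0=\cO_T$, $\cL_v\cL_w=\cL_{v+w}$, and $xy=\zeta^{\langle v,w\rangle}yx$ for all local sections $x$ of $\cL_v$ and $y$ of $\cL_w$. For $u\neq0$ we denote by $\cE_u$ the commutative subalgebra $\bigoplus_{a\in\F_p}\cL_{au}$.

An armature over $F$ is \emph{anisotropic} if $\cE_u$ is a field for all $u\neq0$, and \emph{isotropic} otherwise.
\end{defn}

If $x$ is a local generator of $\cL_v$, then $x^p$ generates $\cO_T$, so $x$ is invertible.

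\begin{ex}\label{standard}
Let $v_1,w_1,\dots,v_m,w_m$ be a symplectic basis of $V$. Given an armature over $F$, choose generators $x_i$ of $\cL_{v_i}$ and $y_i$ of $\cL_{w_i}$. They give an isomorphism
\[
A\cong (x_1^p,y_1^p)\otimes\dots\otimes(x_m^p,y_m^p).
\]
Conversely, a product of $m$ symbol algebras has an armature whose lines are spanned by the monomials in the standard generators.
\end{ex}

\begin{lem}\label{shorten}
If $A$ has an isotropic armature, then $\ell([A])\leq m-1$.
\end{lem}

\begin{proof}
Assume that $\cE_u$ is not a field, and let $x$ generate $\cL_u$. As $\cE_u\cong F[X]/(X^p-x^p)$, the element $x^p$ is a $p$-th power in $F$. Complete $u=v_1$ to a symplectic basis. Then the first factor in Example \ref{standard} is split.
\end{proof}

We now describe how to modify an armature $(\cL_v)$ over $T$. Fix $u\neq0$, and let $\sigma$ be the automorphism of $\cE_u$ which multiplies $\cL_{au}$ by $\zeta^a$. For an invertible section $t$ of $\cE_u$ and $n\geq0$ set
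\[
t_n:=t\,\sigma(t)\cdots\sigma^{n-1}(t).
\]
Note that $t_{n+n'}=t_n\sigma^n(t_{n'})$. The section $t_p$ is fixed by $\sigma$, so it is a unit of $\cO_T$.

\begin{lem}\label{move}
For $v\in V$ set $\cL'_v:=t_n\cL_v$, where $n\geq0$ is any integer congruent to $\langle v,u\rangle$. Then $(\cL'_v)$ is an armature over $T$. It only depends on the line $\cO_Tt\subset\cE_u$.
\end{lem}

\begin{proof}
As $t_p\in\cO_T^\times$, the line bundle $\cL'_v$ does not depend on the choice of $n$. If $x$ is a section of $\cL_v$ and $z$ one of $\cE_u$, then $xz=\sigma^n(z)x$. Hence for a section $y$ of $\cL_w$ and $n'\equiv\langle w,u\rangle$ we have
\[
(t_nx)(t_{n'}y)=t_{n+n'}\,xy .
\]
This gives both $\cL'_v\cL'_w=\cL'_{v+w}$ and the commutation rule. The number $\langle v,u\rangle$ is constant on $v+\F_pu$, and left multiplication by $t_n$ is an automorphism of $\cE_u\cL_v=\bigoplus_a\cL_{v+au}$. So $A\otimes_F\cO_T$ is the direct sum of the $\cL'_v$. The last claim is clear.
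\end{proof}

\begin{defn}
We call $(\cL'_v)$ a \emph{modification} of $(\cL_v)$. An armature over $F$ is \emph{rigid} if every armature obtained from it by a finite, possibly empty, sequence of modifications over $F$ is anisotropic.
\end{defn}

\begin{rem}
In a symplectic basis starting with $u$, a modification multiplies the second entry of the first symbol $(a,b)$ by a norm from $F[X]/(X^p-a)$. It is important that $u$ may be any nonzero vector, so that successive modifications mix the factors of $A$.
\end{rem}

\section{Stable ideals in polynomial rings}\label{ideals}

Let $W$ be a finite dimensional $\F_p$-vector space. In this section \emph{ideal} always means a homogeneous ideal different from the whole ring. For an ideal $J\subset\Sym(W)$ we set
\[
\tp(J):=\sup\{d\mid J_d\neq\Sym^d(W)\}\in\mathbb{N}\cup\{\infty\}.
\]
The quotient by $J$ is generated in degree one, so it is nonzero in every degree $d$ with $0\leq d\leq\tp(J)$.

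A \emph{reflection} is an element $s\in\GL(W)$ of the form $s(w)=w+\varphi(w)u$, with $u\in W$ and $\varphi\in W^*$ both nonzero. We call $u$ a \emph{root} of $s$. As $s$ acts trivially on $\Sym(W)/(u)$, we can form the divided difference $\Delta_s(f):=(s(f)-f)/u$. It satisfies
\begin{equation}\label{leibniz}
\Delta_s(fg)=\Delta_s(f)\,s(g)+f\,\Delta_s(g).
\end{equation}
Let $D_\varphi$ be the derivation of $\Sym(W)$ extending $\varphi$. By Equation (\ref{leibniz}) we have
\begin{equation}\label{derivative}
\Delta_s(f)\equiv D_\varphi(f)\pmod u .
\end{equation}

\begin{defn}
An ideal $J$ is \emph{$s$-stable} if $\Delta_s(J)\subset J$, or equivalently $(s-1)J\subset uJ$. It is \emph{$\GL$-stable} if it is $s$-stable for all reflections $s$.
\end{defn}

An $s$-stable ideal satisfies $s(J)=J$. The next lemma restricts stable ideals in low degrees.

\begin{lem}\label{orbit}
Let $G\subset\GL(W)$ be generated by a set $\mathcal{R}$ of reflections. Assume that there are an injective linear map $\iota:W\to\overline{\F}_p$ and an element $g\in G$ with $\iota\circ g=\lambda\iota$, where $\lambda\in\overline{\F}_p^\times$ has order $n$. Then there is an ideal $\fa\subset\Sym(W)$ with the following properties:
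\begin{enumerate}
\item No nonzero element of $W$ is a zero divisor modulo $\fa$.
\item The ideal $\fa$ is $s$-stable for all $s\in\mathcal{R}$.
\item If an ideal $J$ is $s$-stable for all $s\in\mathcal{R}$, then $J_d\subset\fa$ for all $d<n$.
\end{enumerate}
\end{lem}

\begin{proof}
Extend $\iota$ to a ring morphism $\Sym(W)\to\overline{\F}_p$. Let $\fa$ be spanned by the homogeneous $f$ with $\iota(h(f))=0$ for all $h\in G$. This is a $G$-invariant ideal. Property (1) holds because $\iota(h(w))\neq0$ for $w\neq0$. If $f\in\fa$, then $u\Delta_s(f)=s(f)-f\in\fa$, so (2) follows from (1).

We show (3) by induction on $d$, starting with $J_0=0$. Take $f\in J_d$ with $0<d<n$. For all $s\in\mathcal{R}$ we have $\Delta_s(f)\in J_{d-1}\subset\fa$, hence $s(f)\equiv f$ modulo $\fa$. So $h(f)\equiv f$ modulo $\fa$, and thus $\iota(h(f))=\iota(f)$, for all $h\in G$. For $h=g$ this reads $\lambda^d\iota(f)=\iota(f)$. Hence $\iota(f)=0$, and $f\in\fa$.
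\end{proof}

\begin{lem}\label{root}
Let $k=\dim W$, and let $J\subset\Sym(W)$ be a $\GL$-stable ideal with $D_\varphi(J)\subset J$ for all $\varphi\in W^*$. Then $K:=\{f\mid f^p\in J\}$ is a $\GL$-stable ideal, and
\[
\tp(J)+k\geq p\,(\tp(K)+k).
\]
\end{lem}

\begin{proof}
Clearly $K$ is an ideal. Let $f\in K$, and let $s$ be a reflection with root $u$. Then
\[
u^{p-1}\Delta_s(f)^p=\Delta_s(f^p)\in J .
\]
Choose $\psi\in W^*$ with $\psi(u)=1$. Applying $D_\psi^{p-1}$ gives $\Delta_s(f)^p\in J$, so $\Delta_s(f)\in K$.

Let $x_1,\dots,x_k$ be a basis of $W$. If $f\notin K$ is homogeneous, then $f^p(x_1\cdots x_k)^{p-1}\notin J$, because differentiating $p-1$ times with respect to each $x_i$ yields $\pm f^p$. This proves the inequality.
\end{proof}

\begin{lem}\label{general}
Let $k=\dim W$, and let $K\subset\Sym(W)$ be a $\GL$-stable ideal. Then
\[
\tp(K)+k\geq \sum_{i=0}^{k-1}(p^k-p^i).
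\]
\end{lem}

\begin{proof}
We use induction on $k$, the case $k=0$ being trivial. Let $k\geq1$ and identify $W$ with $\F_{p^k}$. The group $\GL(W)$ is generated by reflections and contains the multiplication by a generator of $\F_{p^k}^\times$. So Lemma \ref{orbit} applies with $n=p^k-1$. Fix $0\neq u\in W$ and set $a:=p^k-2$. By (1) and (3) of that lemma, $u^a\notin K$. Hence
\[
K':=\{f\mid u^af\in K\}
\]
is an ideal. It is $s$-stable for every reflection $s$ with $s(u)=u$, because then $\Delta_s$ commutes with multiplication by $u$.

Let $\overline{W}:=W/\F_pu$, and let $J$ be the image of $K'$ in $\Sym(\overline{W})$. Using a splitting $W\cong\F_pu\oplus\overline{W}$, every reflection of $\overline{W}$ lifts to one fixing $u$. So $J$ is $\GL$-stable. For $0\neq\varphi\in\overline{W}^*$ the reflection $w\mapsto w+\varphi(w)u$ also fixes $u$, so $D_\varphi(J)\subset J$ by Equation (\ref{derivative}). Lemma \ref{root} and the induction assumption give
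\[
\tp(J)+k-1\geq p\sum_{i=0}^{k-2}(p^{k-1}-p^i)=\sum_{i=1}^{k-1}(p^k-p^i).
\]
The claim follows, as $\tp(K)\geq a+\tp(K')\geq p^k-2+\tp(J)$.
\end{proof}

\begin{nota}
Let $V$ be as in Section \ref{armatures}, and set $S:=\Sym(V)$. For $0\neq u\in V$ let $\tau_u$ be the transvection $v\mapsto v+\langle v,u\rangle u$, and write $\Delta_u(f):=(\tau_u(f)-f)/u$. We call an ideal of $S$ \emph{$\Sp$-stable} if it is $\tau_u$-stable for all $u\neq0$. Recall that the $\tau_u$ generate $\Sp(V)$.
\end{nota}

\begin{lem}\label{lagrangian}
Let $I\subset S$ be an $\Sp$-stable ideal, and let $L\subset V$ be a Lagrangian subspace. Then
\[
\tp(I+LS)\geq\sum_{i=1}^m(p^{m+1}-p^i)-m .
\]
\end{lem}

\begin{proof}
Let $\overline{V}:=V/L$, and let $\overline{I}$ be the image of $I$ in $\Sym(\overline{V})=S/LS$. The linear forms on $\overline{V}$ are the $\varphi=\langle\,\cdot\,,u\rangle$ with $u\in L$. So $D_\varphi(\overline{I})\subset\overline{I}$ for all $\varphi\in\overline{V}^*$ by Equation (\ref{derivative}). By Lemma \ref{root} and Lemma \ref{general}, it remains to show that $\overline{I}$ is $\GL$-stable.

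A reflection of $\overline{V}$ has the form $s(\overline{v})=\overline{v}+\langle v,u\rangle\overline{w}$ with $0\neq u\in L$, $w\notin L$, and $c:=\langle w,u\rangle\neq-1$. Let $P$ be the plane spanned by $u$ and $w$. We claim that there is a product $g$ of transvections $\tau_x$ with $x\in P$ which preserves $L$ and induces $s$.

If $c=0$, take $g=\tau_{u+w}\tau_u^{p-1}\tau_w^{p-1}$. Then
\[
g(v)=v+\langle v,u\rangle w+\langle v,w\rangle u ,
\]
which has the required properties. If $c\neq0$, then $V=P\oplus P^\perp$ and $L=\F_pu\oplus(L\cap P^\perp)$. Let $g$ be the identity on $P^\perp$, and set $g(w)=(1+c)w$ and $g(u)=(1+c)^{-1}u$. This element preserves $L$ and induces $s$. It lies in $\SL(P)$, which is generated by the $\tau_x$ with $x\in P$.

Write $g=\tau_{x_1}\cdots\tau_{x_k}$ with $x_i\in P$. Then
\[
(g-1)I\subset\sum_{i=1}^k(\tau_{x_i}-1)\,\tau_{x_{i+1}}\cdots\tau_{x_k}(I)\subset\sum_{i=1}^kx_iI\subset uI+wI .
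\]
Modulo $L$ this gives $(s-1)\overline{I}\subset\overline{w}\,\overline{I}$. Hence $\overline{I}$ is $s$-stable.
\end{proof}

\begin{prop}\label{symplectic}
Every $\Sp$-stable ideal $J\subset S$ satisfies
\[
\tp(J)\geq mp^{m+1}-\sum_{i=1}^{m-1}p^i-m\geq(m-1)p^{m+1}.
\]
\end{prop}

\begin{proof}
The sum $I$ of all $\Sp$-stable ideals is again one, and it suffices to prove the claim for $I$. The homogeneous $\Sp(V)$-invariants of positive degree generate an $\Sp$-stable ideal of finite codimension. So $D:=\tp(I)$ is finite.

We first show that $S/I$ satisfies Poincar\'e duality. Let $\phi$ be a nonzero linear form on $S$ which vanishes on $I$ and on $S_d$ for all $d\neq D$. Consider the ideal
\[
I':=\{f\mid\phi(fS)=0\}\supset I .
\]
We have $\phi\circ\Delta_u=0$, because $\Delta_u(S_{D+1})=\Delta_u(I_{D+1})\subset I$. For $f\in I'$ and $g\in S$, Equation (\ref{leibniz}) therefore gives $\phi(\Delta_u(f)\tau_u(g))=0$. Hence $I'$ is $\Sp$-stable, so $I'=I$. This means that $\phi$ defines a perfect pairing between $(S/I)_d$ and $(S/I)_{D-d}$ for all $d$.

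Next we check that Lemma \ref{orbit} applies to $\Sp(V)$ and the $\tau_u$ with $n=p^m+1$. Set $q:=p^m$, and choose $0\neq\delta\in\F_{q^2}$ with $\delta^q=-\delta$. We may identify $V$ with $\F_{q^2}$, endowed with the non-degenerate alternating form
\[
\langle x,y\rangle=\mathrm{Tr}_{\F_q/\F_p}\bigl(\delta(xy^q-x^qy)\bigr).
\]
Multiplication by an element of order $q+1$ preserves this form, as required. Let $\fa$ be the ideal given by the lemma. By (2) we have $\fa\subset I$.

Now let $L\subset V$ be Lagrangian, and set $e:=\sum_{i=1}^m(p^{m+1}-p^i)-m$. By Lemma \ref{lagrangian} there is a nonzero linear form on $S_e$ vanishing on $(I+LS)_e$. By duality it has the form $f\mapsto\phi(gf)$ for some $g\in S_{D-e}$ with $g\notin I$. Take $0\neq u\in L$. Then $\phi(ugS)=0$, so $ug\in I$. If we had $D-e+1\leq p^m$, then (3) and (1) of Lemma \ref{orbit} would give $ug\in\fa$ and $g\in\fa\subset I$, a contradiction. Hence $D\geq e+p^m$, which is the first inequality. The second holds because both $\sum_{i=1}^{m-1}p^i$ and $m$ are at most $p^m$.
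\end{proof}

\begin{ex}
For $m=1$ the invariants of $\Sp(V)=\SL_2(\F_p)$ form a polynomial ring on generators of degrees $p+1$ and $p^2-p$. They generate an $\Sp$-stable ideal $J$ with $\tp(J)=p^2-1$. So in this case the first inequality is an equality.
\end{ex}

\section{The towers of modifications of an armature}\label{towers}

Assume that $\zeta\in F$, and let $A$ be a central simple $F$-algebra of degree $p^m$ with an armature $(A_v)_{v\in V}$ over $F$. To every finite sequence $\bu$ of nonzero vectors of $V$ we attach the following data:
\begin{itemize}
\item a tower $Z_\bu$ with line bundles $\cL_v$ for $v\in V$;
\item an open subscheme $Z^\circ_\bu\subset Z_\bu$;
\item embeddings of the $\cL_v|_{Z_\bu^\circ}$ in $A\otimes_F\cO_{Z^\circ_\bu}$ whose images form an armature.
\end{itemize}
For the empty sequence we take $Z_\bu=Z^\circ_\bu=\Spec(F)$ and $\cL_v=A_v$. Assume that the data are given for $\bu$, and let $\bu'=(\bu,u)$. We set
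\[
\pi:Z_{\bu'}:=\PP\Bigl(\bigoplus_{a\in\F_p}\cL_{au}\Bigr)\to Z_\bu
\qquad\text{and}\qquad
\cL'_v:=\cO(-1)^{\otimes n}\otimes\pi^*\cL_v ,
\]
where $n\in\{0,\dots,p-1\}$ represents $\langle v,u\rangle$. Over $Z^\circ_\bu$ this is the projective bundle of the algebra $\cE_u$. Let $Z^\circ_{\bu'}\subset\pi^{-1}(Z^\circ_\bu)$ be the open subscheme on which a local generator $t$ of $\cO(-1)\subset\pi^*\cE_u$ is invertible. There we embed $\cL'_v$ by $t^{\otimes n}\otimes x\mapsto t_nx$. This does not depend on the choice of $t$, and the images form an armature by Lemma \ref{move}.

With $\xi=c_1(\cO(-1))$ we have
\begin{equation}\label{recursion}
c_1(\cL'_v)=\pi^*c_1(\cL_v)+\langle v,u\rangle\,\xi\in\Ch^1(Z_{\bu'}).
\end{equation}
By induction the map $v\mapsto c_1(\cL_v)$ is therefore linear for every $\bu$. It extends to a morphism of graded rings
\[
c_\bu:S=\Sym(V)\to\Ch(Z_\bu).
\]

\begin{lem}\label{stable}
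The ideal $J:=\bigcap_\bu\ker(c_\bu)$ is $\Sp$-stable.
\end{lem}

\begin{proof}
It is homogeneous and does not contain $1$. Fix $u\neq0$. For $f\in S$ let $\tilde f(X)\in S[X]$ be the image of $f$ under the ring morphism given by $v\mapsto v+\langle v,u\rangle X$. We claim that
\begin{equation}\label{newton}
\tilde f(X)\equiv\sum_{i=0}^{p-1}\frac{\Delta_u^i(f)}{i!}\prod_{b=0}^{i-1}(X-bu)
\qquad\text{modulo }\prod_{a=0}^{p-1}(X-au).
\end{equation}
As $S$ is a domain, it suffices to compare both sides at $X=au$ for $a=0,\dots,p-1$. The left side gives $\tau_u^a(f)$. The right side gives $\sum_i\binom ai u^i\Delta_u^i(f)$. These are equal, because $\tau_u=1+u\Delta_u$ and $\Delta_u$ commutes with multiplication by $u$.

Let $\bu$ be any sequence and $\bu'=(\bu,u)$. We map $S[X]$ to $\Ch(Z_{\bu'})$ by $\pi^*c_\bu$ and $X\mapsto\xi$. By Equation (\ref{recursion}), $\tilde f(X)$ is sent to $c_{\bu'}(f)$. By Equation (\ref{pb}), the modulus in Equation (\ref{newton}) is sent to zero. Hence
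\[
c_{\bu'}(f)=\sum_{i=0}^{p-1}\frac{\pi^*c_\bu(\Delta_u^i(f))}{i!}\prod_{b=0}^{i-1}\bigl(\xi-b\,\pi^*c_\bu(u)\bigr).
\]
The $p$ products on the right form a basis of $\Ch(Z_{\bu'})$ over $\Ch(Z_\bu)$. So if $f\in J$, then $c_\bu(\Delta_u(f))=0$. As $\bu$ was arbitrary, $\Delta_u(f)\in J$.
\end{proof}

The ideal $J$ is defined by intersection numbers which do not depend on the algebra $A$. The algebra enters through the next lemma.

\begin{lem}\label{vanishing}
Assume that $F$ is $p$-special and that the armature $(A_v)$ is rigid. Then $J$ contains $S_d$ for $d=p^m\ind(A)$.
\end{lem}

\begin{proof}
We first show by induction on $\bu$ that every point of $Z_\bu(F)$ lies in $Z^\circ_\bu$, and that the armature at this point is obtained from $(A_v)$ by modifications over $F$. Take a point of $Z_{\bu'}(F)$ with $\bu'=(\bu,u)$. By the induction assumption and rigidity, the armature at its image in $Z_\bu$ is anisotropic. So the point is a line in a field $\cE_u$, and it is spanned by an invertible element. This proves the claim.

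Now fix $\bu$ and set $T:=Z_\bu^\circ$. We will show that near the rational points the bundles $\cL_v$ come from a variety of dimension $d-1$.

Let $e_1,\dots,e_{2m}$ be a basis of $V$. Choose generators $y_i$ of $A_{e_i}$, and set $a_i:=y_i^p\in F^\times$. Let $P\to T$ be the scheme of tuples $x=(x_1,\dots,x_{2m})$ with $x_i\in\cL_{e_i}$ and $x_i^p=a_i$. It is a torsor under the constant group $\Gamma:=\mu_p^{2m}$, and each $\cL_{e_i}|_T$ is the line bundle associated with $P$ and a character of $\Gamma$.

The $x_i$ satisfy the relations which define $A$ in terms of the $y_i$. So there is an automorphism $g(x)$ of $A\otimes_F\cO_P$ sending $y_i$ to $x_i$ for all $i$, and it maps $A_w\otimes_F\cO_P$ onto the pullback of $\cL_w$ for all $w\in V$. By the Skolem--Noether theorem we get a morphism $g:P\to\PGL_1(A)$. We embed $\Gamma$ in $\PGL_1(A)$ by letting $\gamma=(\gamma_i)$ multiply $y_i$ by $\gamma_i$. Then $g(\gamma x)=g(x)\gamma$. As the form on $V$ is non-degenerate, every $\gamma\neq1$ is the conjugation by a generator $y_\gamma$ of $A_w$ for some $w\neq0$.

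Let $M\subset A$ be a minimal left ideal, and fix $0\neq\varepsilon\in M$. We have $\dim_FM=p^m\ind(A)=d$. The group $\PGL_1(A)$ acts on $\PP(M)$ by left multiplication. Consider
\[
h:P\to\PP(M),\qquad x\mapsto g(x)^{-1}[\varepsilon].
\]
It satisfies $h(\gamma x)=\gamma^{-1}h(x)$. Let $U\subset\PP(M)$ be the open subscheme on which $\Gamma$ acts freely. Then $h^{-1}(U)$ is the preimage of an open subscheme $T'\subset T$, and $h$ induces a morphism $T'\to U/\Gamma$. Up to inversion in $\Gamma$, the torsor $P|_{T'}$ is the pullback of $U\to U/\Gamma$. So the $\cL_{e_i}|_{T'}$ are pulled back from $U/\Gamma$, which is smooth of dimension $d-1$. Hence $c_\bu(f)$ vanishes on $T'$ for all $f\in S_d$.

By Lemma \ref{injective} it remains to show that $T'$ contains every $z\in Z_\bu(F)$. Assume that $z\notin T'$, and let $x\in P(\overline{F})$ lie over $z$. Then $h(x)$ is fixed by some $\gamma\neq1$. This means that the element $g(x)(y_\gamma)$ of $A\otimes_F\overline{F}$ maps $\varepsilon$ to a scalar multiple of $\varepsilon$. This element spans $\cL_w(z)\otimes_F\overline{F}$, where $\cL_w(z)\subset A$ is the fiber at $z$ and $w\neq0$. So if $b\in A$ generates $\cL_w(z)$, then $b\varepsilon=\mu\varepsilon$ for some $\mu\in\overline{F}$. As $b\varepsilon$ and $\varepsilon$ lie in $A$, we have $\mu\in F$. Then $b-\mu$ is a nonzero element of $\cE_w(z)$ which is not invertible. This is impossible, because the armature at $z$ is anisotropic.
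\end{proof}

\section{The symbol length of algebras of prime exponent}\label{length}

We now compare the two estimates for the ideal $J$. The result says that a product of too many symbols can be shortened by modifications alone, without adding symbols first.

\begin{prop}\label{chain}
Let $F$ be $p$-special, and let $A$ be a central simple $F$-algebra of degree $p^m$ with $\ind(A)\leq(m-1)p$. Then every armature of $A$ over $F$ can be transformed into an isotropic one by finitely many modifications.
\end{prop}

\begin{proof}
Otherwise $A$ has a rigid armature. Let $J$ be the ideal of Lemma \ref{stable}. By Lemma \ref{vanishing} we have
\[
\tp(J)<p^m\ind(A)\leq(m-1)p^{m+1}.
\]
As $J$ is $\Sp$-stable, this contradicts Proposition \ref{symplectic}.
\end{proof}

\begin{thm}\label{main}
Let $F$ be a field of characteristic different from $p$, and let $\alpha\in\Br(F)$ have exponent $p$. Then
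\[
\ell_p(\alpha)\leq\frac{\ind(\alpha)}{p}.
\]
\end{thm}

\begin{proof}
Let $\alpha'$ be the image of $\alpha$ in $\Br(F^{(p)})$. By (\ref{ms}) the number $m:=\ell(\alpha')$ is finite. An expression of $\alpha'$ as a sum of $m$ symbols is already valid over a finite subextension of $F^{(p)}$ containing $\zeta$. Hence $\ell_p(\alpha)\leq m$, and we may assume that $m\geq1$.

Let $A$ be a product of $m$ symbol algebras over $F^{(p)}$ representing $\alpha'$. It has an armature by Example \ref{standard}, and it has no isotropic one by Lemma \ref{shorten}. So Proposition \ref{chain} gives $\ind(A)>(m-1)p$. As $\alpha'\neq0$, the index of $A$ is divisible by $p$. Therefore $mp\leq\ind(A)\leq\ind(\alpha)$.
\end{proof}

\begin{cor}
Let $\alpha$ have exponent $p$ and index $p^j$. Over a finite extension of $F$ of degree prime to $p$, the class $\alpha$ is split by an elementary abelian $p$-extension of rank at most $p^{j-1}$.
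\end{cor}

\begin{proof}
Adjoin a $p$-th root of the first entry of each symbol.
\end{proof}

\begin{rem}\label{limits}
The extension of degree prime to $p$ is needed in Lemma \ref{injective}, where intersection numbers only detect closed points of degree prime to $p$. Our argument does not bound the degree of this extension in terms of $\ind(\alpha)$, and it does not decide whether $\ell(\alpha)\leq\ind(\alpha)/p$ holds over $F$ itself. We make no claim about algebras of exponent $p^s$ with $s\geq2$.
\end{rem}

\section{Algebras of maximal symbol length}\label{example}

We now show that Theorem \ref{main} is optimal. Fix $j\geq1$ and set $n:=p^{j-1}$. Let $F_0:=\mathbb{Q}(\mu_{pn})$, and let $F:=F_0(t,y_0,\dots,y_{n-1})$ be a rational function field. Let $E:=F(\theta)$ with $\theta^n=t$, and set
\[
y:=\sum_{i=0}^{n-1}y_i\theta^i,\qquad \beta:=N_{E/F}\{\theta,y\}\in K_2(F).
\]
Let $\alpha\in\Br(F)[p]$ be the image of $\beta$. We bound its symbol length from below by reducing the differential form of $\beta$ modulo $p$. For other lower bounds obtained in characteristic $p$, see \cite{CM}.

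\begin{prop}\label{sharp}
The class $\alpha$ has exponent $p$ and index $p^j$, and $\ell_p(\alpha)=p^{j-1}$.
\end{prop}

\begin{proof}
The extension $E/F$ is Galois, so $\beta_E=\sum_\sigma\{\sigma\theta,\sigma y\}$, where $\sigma$ runs through its Galois group. Each $\sigma\theta/\theta$ lies in $\mu_n$ and is a $p$-th power in $F_0$. Hence $\alpha$ is split by $E(\theta^{1/p})$, and $\ind(\alpha)\leq pn$. By Theorem \ref{main} it suffices to show that $\ell_p(\alpha)\geq n$.

Let $F'/F$ have degree prime to $p$, and assume that $\alpha_{F'}$ is a sum of $m$ symbols. By (\ref{ms}) we have
\begin{equation}\label{k2}
\beta_{F'}=\sum_{i=1}^m\{a_i,b_i\}+p\beta'
\end{equation}
with $\beta'\in K_2(F')$. Consider the map $\dlog:K_2(F')\to\Omega^2_{F'/F_0}$ sending $\{a,b\}$ to $\dlog a\wedge\dlog b$. Let $\rho:=\frac1n\mathrm{Tr}_{E/F}$. This is the projection to the coefficient of $1$ in the basis $1,\theta,\dots,\theta^{n-1}$. Computing over $E$, where $\dlog\sigma\theta=\frac1n\dlog t$, we find
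\begin{equation}\label{form}
\dlog\beta=\dlog t\wedge\eta\qquad\text{with}\qquad\eta:=\sum_{i=0}^{n-1}\rho(\theta^i/y)\,dy_i .
\end{equation}

\medskip

We now reduce modulo $p$. Let $\varpi$ be a uniformizer for the valuation of $F_0$ above $p$, and extend this valuation to $F$ by the Gauss norm. Let $R$ be the valuation ring. Its residue field is $k=\F_p(t,y_0,\dots,y_{n-1})$. The ring $R[\theta]$ is local with residue field $k(\theta)$, and $y$ is a unit in it. So the coefficients of $\eta$ lie in $R$, and their reductions are given by the same formula, with $\rho$ the projection $k(\theta)\to k$.

As $[F':F]$ is prime to $p$, the valuation has an extension $\nu$ to $F'$ whose ramification index $e$ and residue degree are prime to $p$. We normalize $\nu$ to have value group $\mathbb{Z}$. Its residue field $k'$ is separable over $k$, so $dt,dy_0,\dots,dy_{n-1}$ is a basis of $\Omega^1_{k'}$.

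Let $\partial$ be the partial derivative with respect to $t$ or to some $y_i$. It preserves $R$ and kills $\varpi$, so it extends to every finite \'etale algebra over the completion $\widehat{R}$. The completed valuation ring of $\nu$ is obtained from such an algebra by adjoining a uniformizer $\pi$ with $\pi^e=\varpi u$, where $u$ is a unit. As $\partial\pi=\pi\,\partial u/(eu)$, the derivation $\partial$ preserves the valuation ring of $\nu$ and its maximal ideal, and it induces the corresponding derivation of $k'$.

Choose an integer $e'$ with $ee'\equiv1$ modulo $p$. For $a\in F'^\times$ the element $c:=(a^e\varpi^{-\nu(a)})^{e'}$ is a unit with $\dlog c=ee'\dlog a$. Hence $\dlog a$ has integral coefficients, and it reduces to $\dlog\overline{c}$. In particular $p\dlog\beta'$ reduces to zero. So Equation (\ref{k2}) and Equation (\ref{form}) give
\begin{equation}\label{reduced}
\dlog t\wedge\eta=\sum_{i=1}^m\dlog f_i\wedge\dlog g_i\in\Omega^2_{k'}
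\end{equation}
for some $f_i,g_i\in k'^\times$. Here $\eta\neq0$, because $\sum_iy_i\rho(\theta^i/y)=1$. So $\dlog t$ and $\eta$ are linearly independent.

\medskip

Let $\mathfrak{g}$ be the space of derivations of $k'$ which kill all $f_i$ and $g_i$. We claim that $\mathfrak{g}=0$. Note that $\mathfrak{g}$ is closed under $p$-th powers. Contracting Equation (\ref{reduced}) with $\partial\in\mathfrak{g}$ gives $\partial t=0$ and $\eta(\partial)=0$. So $\partial$ extends to the field $k'(\theta)$, which has degree $n$ over $k'$, by $\partial\theta=0$. Set $\lambda(\partial):=\partial(y)/y$. As operators we have $y^{-1}\circ\partial\circ y=\partial+\lambda(\partial)$, so Jacobson's formula for the $p$-th power of a sum gives
\begin{equation}\label{jacobson}
\lambda(\partial^p)=\lambda(\partial)^p+\partial^{p-1}(\lambda(\partial)).
\end{equation}
For $0\leq s\leq j-1$ let $\rho_s$ be the $k'$-linear endomorphism of $k'(\theta)$ which fixes $\theta^i$ if $n/p^s$ divides $i$, and kills it otherwise. Then $\rho_0=\rho$, and $\rho_{j-1}$ is the identity. The $\rho_s$ commute with $\partial$, and $\rho_s(z^p)=\rho_{s+1}(z)^p$ for $s<j-1$.

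We have $\rho_0(\lambda(\partial))=\eta(\partial)=0$ for all $\partial\in\mathfrak{g}$. If $\rho_s\circ\lambda$ vanishes on $\mathfrak{g}$ and $s<j-1$, then applying $\rho_s$ to Equation (\ref{jacobson}) shows that $\rho_{s+1}\circ\lambda$ vanishes on $\mathfrak{g}$. Hence $\lambda(\partial)=0$ for all $\partial\in\mathfrak{g}$. This means that $\partial y_i=0$ for all $i$, so $\partial=0$, as claimed.

It follows that the $k'$-linear map
\[
\partial\mapsto\bigl(\partial f_i/f_i,\ \partial g_i/g_i\bigr)_{1\leq i\leq m}\in k'^{2m}
\]
is injective on the derivations of $k'$. By Equation (\ref{reduced}), it sends the $n$-dimensional space of derivations with $\partial t=0$ to an isotropic subspace for the standard symplectic form on $k'^{2m}$. Hence $n\leq m$.
\end{proof}

For $p=2$ we can translate these results into quadratic forms. Let $I^kF$ be the $k$-th power of the fundamental ideal in the Witt ring of $F$.

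\begin{cor}\label{forms}
Let $F$ have characteristic different from $2$, and let $q$ be a quadratic form in $I^2F$ whose Clifford invariant has index $r\geq2$. Then there is an extension $F'/F$ of odd degree such that $q_{F'}$ is congruent modulo $I^3F'$ to a form of dimension at most $r+2$. For no power $r\geq2$ of $2$ can the number $r+2$ be lowered.
\end{cor}

\begin{proof}
By Merkurjev's theorem the Clifford invariant is an isomorphism $I^2/I^3\to\Br[2]$ over every field of characteristic different from $2$, see \cite[Chapter VIII]{EKM}. A Brauer class is a sum of $m$ quaternion classes if and only if it is the Clifford invariant of a form of dimension $2m+2$ in $I^2$. Indeed, $m$ norm forms of quaternion algebras can be scaled so that their sum contains $m-1$ hyperbolic planes. Conversely, the Clifford algebra of a form of dimension $2m+2$ with trivial discriminant is Brauer equivalent to a product of $m$ quaternion algebras, see \cite[Chapter V]{Lam}. So the two claims follow from Theorem \ref{main} and Proposition \ref{sharp}.
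\end{proof}

\begin{thebibliography}{ABGV11}

\bibitem[Alb39]{Alb} A.~A. Albert, \emph{Structure of algebras}, Amer. Math. Soc. Colloq. Publ. 24, 1939.

\bibitem[ART79]{ART} S.~A. Amitsur, L.~H. Rowen and J.-P. Tignol, \emph{Division algebras of degree 4 and 8 with involution}, Israel J. Math. 33 (1979), 133--148.

\bibitem[ABGV11]{ABGV} A. Auel, E. Brussel, S. Garibaldi and U. Vishne, \emph{Open problems on central simple algebras}, Transform. Groups 16 (2011), 219--264.

\bibitem[CM19]{CM} A. Chapman and K. McKinnie, \emph{Essential dimension, symbol length and $p$-rank}, arXiv:1908.08844.

\bibitem[Dem74]{Dem} M. Demazure, \emph{D\'esingularisation des vari\'et\'es de Schubert g\'en\'eralis\'ees}, Ann. Sci. \'Ecole Norm. Sup. (4) 7 (1974), 53--88.

\bibitem[EKM08]{EKM} R. Elman, N. Karpenko and A. Merkurjev, \emph{The algebraic and geometric theory of quadratic forms}, Amer. Math. Soc. Colloq. Publ. 56, 2008.

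\bibitem[Flo13]{Flo} M. Florence, \emph{On the symbol length of $p$-algebras}, Compos. Math. 149 (2013), 1353--1363.

\bibitem[Ful98]{Ful} W. Fulton, \emph{Intersection theory}, second edition, Springer, 1998.

\bibitem[GS06]{GS} P. Gille and T. Szamuely, \emph{Central simple algebras and Galois cohomology}, Cambridge University Press, 2006.

\bibitem[HW09]{HW} C. Haesemeyer and C. Weibel, \emph{Norm varieties and the chain lemma (after Markus Rost)}, in: Algebraic topology, Abel Symp. 4, Springer, 2009, 95--130.

\bibitem[Jac91]{Jac} B. Jacob, \emph{Indecomposable division algebras of prime exponent}, J. Reine Angew. Math. 413 (1991), 181--197.

\bibitem[KP85]{KP} V.~G. Kac and D.~H. Peterson, \emph{Generalized invariants of groups generated by reflections}, in: Geometry today (Rome, 1984), Progr. Math. 60, Birkh\"auser, 1985, 231--249.

\bibitem[Lam05]{Lam} T.~Y. Lam, \emph{Introduction to quadratic forms over fields}, Grad. Stud. Math. 67, Amer. Math. Soc., 2005.

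\bibitem[Mat16]{Mat} E. Matzri, \emph{Symbol length in the Brauer group of a field}, Trans. Amer. Math. Soc. 368 (2016), 413--427. Numbering as in arXiv:1402.0332.

\bibitem[MS82]{MS} A.~S. Merkurjev and A.~A. Suslin, \emph{$K$-cohomology of Severi--Brauer varieties and the norm residue homomorphism}, Izv. Akad. Nauk SSSR Ser. Mat. 46 (1982), 1011--1046.

\bibitem[Ros99]{Ros} M. Rost, \emph{The chain lemma for Kummer elements of degree 3}, C. R. Acad. Sci. Paris S\'er. I Math. 328 (1999), 185--190.

\bibitem[Tig78]{Tig78} J.-P. Tignol, \emph{Sur les classes de similitude de corps \`a involution de degr\'e 8}, C. R. Acad. Sci. Paris S\'er. A-B 286 (1978), A875--A876.

\bibitem[Tig82]{Tig82} J.-P. Tignol, \emph{Sur les d\'ecompositions des alg\`ebres \`a division en produit tensoriel d'alg\`ebres cycliques}, in: Brauer groups in ring theory and algebraic geometry, Lecture Notes in Math. 917, Springer, 1982, 126--145.

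\bibitem[Tig83]{Tig83} J.-P. Tignol, \emph{Cyclic algebras of small exponent}, Proc. Amer. Math. Soc. 89 (1983), 587--588.

\end{thebibliography}

\end{document}
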